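\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mythm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\ag}{\mathfrak{g}}
\newcommand{\ah}{\mathfrak{h}}
\newcommand{\ac}{\mathfrak{c}}
\newcommand{\ar}{\mathfrak{r}}
\newcommand{\au}{\mathfrak{u}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sh}{\mathsf{h}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ab}{ab}
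\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lip}{Lip}

\title{Coarse weights and $\mathrm L^p$-measure equivalence of polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that integrable measure equivalence of polycyclic groups preserves the Carnot group of the quotient by the exponential radical, together with the configuration of coarse Lyapunov weights. These invariants are complete for groups of Sol type, a class containing nilpotent groups, all groups $\ze^n\rtimes\ze$ and all semisimple groups $\ze^n\rtimes\ze^k$. No other polycyclic group is integrably measure equivalent to a member of this class. When the quotient is abelian, we obtain the classification up to $\Lp^p$-measure equivalence for every finite $p\geq1$.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 37A20, 20F65, 20F16, 22E25.

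\vspace*{2mm}\noindent Keywords and Phrases: Measure equivalence, orbit equivalence, polycyclic groups, Lyapunov weights, Carnot groups.
\end{abstract}

\tableofcontents

\section*{Introduction}

By the Ornstein--Weiss theorem, \emph{measure equivalence} (ME) and \emph{orbit equivalence} (OE) do not separate infinite amenable groups. Asking that the cocycles of a coupling be $p$-integrable gives the finer relations of $\Lp^p$-ME and $\Lp^p$-OE \cite{BFS,DKLMT}. Quasi-isometric amenable groups are $\Lp^\infty$-ME \cite{Sha}, so the question is how much geometry survives for finite $p$.

L\'opez Neumann and Paucar \cite{LP} set the goal of understanding groups up to $\Lp^p$-ME. They prove that Betti numbers of nilpotent groups are preserved by mutually cobounded $\Lp^p$-ME when $p$ is large. For $p=1$, groups of polynomial growth are completely classified.

\begin{thm}[Austin \cite{Aus}; Delabie, Llosa Isenrich and Tessera \cite{DLT}]\label{thm:nil}
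Two finitely generated virtually nilpotent groups are $\Lp^1$-ME if and only if their associated Carnot groups are isomorphic. In that case they are $\Lp^p$-OE for some $p>1$.
\end{thm}

This paper carries the classification into exponential growth. The standard obstructions to $\Lp^1$-ME are growth \cite[Appendix]{Aus} and the isoperimetric profile \cite{DKLMT}, and both are the same for all polycyclic groups of exponential growth. To our knowledge, no two such groups were known to be inequivalent.

\paragraph{Invariants of polycyclic groups}
A virtually polycyclic group $\G$ is virtually a cocompact lattice in a group $G\rtimes T$. Here $T$ is compact and $G$ is a unimodular \emph{triangulable} Lie group: it is simply connected and solvable, and every $\ad\xi$ has real eigenvalues \cite[4.28]{Rag}, \cite[Section 2]{Cor}. We call $G$ a \emph{model} of $\G$.

Let $R$ be the exponential radical of $G$, that is, the intersection of its lower central series. The quotient $Q=G/R$ is nilpotent, and we write $Q_\infty$ for its associated Carnot group. The first layer of $Q_\infty$ is $V=\ag/[\ag,\ag]$. A Cartan subalgebra $\ac$ gives a decomposition
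\[
\ag=\ac\oplus\bigoplus_{\la\neq0}\ag_\la
\]
into generalized weight spaces, with weights $\la\in V^*$. For each open ray $\ell\subset V^*$ containing a weight, put
\[
\au_\ell=\bigoplus_{\la\in\ell}\ag_\la,\qquad \chi_\ell=\sum_{\la\in\ell}(\dim\ag_\la)\,\la .
\]
We call the $\chi_\ell$ the \emph{coarse weights} of $G$. They form a finite set $\W(G)\subset V^*$ with sum zero. The objects attached to a second group $H$ carry a prime.

\begin{mythm}\label{thm:A}
Let $\G$ and $\La$ be virtually polycyclic groups with models $G$ and $H$. If $\G$ and $\La$ are $\Lp^1$-ME, then there is a graded isomorphism $\phi:Q_\infty\to Q'_\infty$ whose first layer $L:V\to V'$ satisfies $L^*\W(H)=\W(G)$.
\end{mythm}

\paragraph{Classification of groups of Sol type}
These invariants turn out to be complete on a large class.

\begin{defn}
The group $G$ is \emph{of Sol type} if:
\begin{enumerate}
\item[(S1)] $[\au_\ell,\au_{\ell'}]=0$ whenever $\ell\neq\ell'$;
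\item[(S2)] every $a\in\ac$ with $\chi_\ell(a)=0$ centralizes $\au_\ell$.
\end{enumerate}
\end{defn}

Such a group is a semidirect product $(\prod_\ell U_\ell)\rtimes Q$, where $Q$ acts on each nilpotent group $U_\ell$ through a one-parameter group of expanding automorphisms. The class is stable under direct products. It contains models of all nilpotent groups, of all groups $\ze^n\rtimes\ze$, and of all groups $\ze^n\rtimes\ze^k$ defined by semisimple matrices.

\begin{mythm}\label{thm:B}
Let $\G$ and $\La$ be virtually polycyclic groups with models $G$ and $H$, and suppose that $G$ is of Sol type. The following are equivalent:
\begin{enumerate}
\item[(1)] $\G$ and $\La$ are $\Lp^1$-ME;
\item[(2)] $\G$ and $\La$ are $\Lp^p$-OE for some $p>1$;
\item[(3)] $H$ is of Sol type, and there is a graded isomorphism $Q_\infty\to Q'_\infty$ whose first layer $L$ satisfies $L^*\W(H)=\W(G)$.
\end{enumerate}
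If $\G$ has exponential growth and $Q$ is abelian, they are also equivalent to:
\begin{enumerate}
\item[(4)] $\G$ and $\La$ are OE with an exponential moment, hence $\Lp^p$-OE for all $p<\infty$.
\end{enumerate}
\end{mythm}

Theorem \ref{thm:nil} is the case in which there are no weights. The Hirsch length and the Lie brackets inside each $\au_\ell$ are forgotten, and so are the individual weights on a ray. The sum of the weights on each ray is remembered exactly.

\paragraph{Applications}
For $M\in\mathrm{GL}_n(\ze)$ write $\G_M=\ze^n\rtimes_M\ze$. Let $J(M)$ be the multiset of sizes of the complex Jordan blocks of $M$ whose eigenvalue has modulus one.

\begin{cor}\label{cor:cyclic}
Let $\G_M$ and $\G_{M'}$ have exponential growth, and let $1\leq p<\infty$. They are $\Lp^p$-ME if and only if $J(M)=J(M')$.
\end{cor}

In particular the groups $\G_M$ with $M$ hyperbolic, in all dimensions, form a single class. So the invariance of Betti numbers in \cite{LP} does not extend to polycyclic groups for any finite $p$. Higher rank is much more rigid.

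\begin{cor}\label{cor:fields}
Let $1\leq p<\infty$.
\begin{enumerate}
\item[(1)] For number fields $k$ and $k'$ with infinite unit groups, $\mathcal O_k\rtimes\mathcal O_k^\times$ and $\mathcal O_{k'}\rtimes\mathcal O_{k'}^\times$ are $\Lp^p$-ME if and only if $k$ and $k'$ have the same number of archimedean places.
\item[(2)] The groups $\ze^4\rtimes\ze^2$ of exponential growth fall into infinitely many $\Lp^p$-ME classes.
\end{enumerate}
\end{cor}

Two problems are not settled here. Outside Sol type the invariants of Theorem \ref{thm:A} are not complete (Section \ref{sec:examples}), and we give no classification there. We also do not decide whether nilpotent groups that are $\Lp^p$-ME for all finite $p$ have isomorphic Mal'cev completions \cite{DLT}, nor the corresponding quasi-isometry conjecture.

\paragraph{Methods and earlier work}
We first differentiate an integrable cocycle at infinity. For nilpotent groups this is Cantrell's theorem \cite{Can}, and for real valued cocycles of solvable groups there is a mean ergodic theorem of Cornulier and Tessera \cite{CT}. The difficulty in exponential growth is to invert the derivative, because the values of a cocycle need not be typical elements of a ball. We overcome it with controlled F{\o}lner pairs \cite{Tes}.

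The coarse weights are then recovered by counting the points from which several nearly straight paths reach prescribed targets. This refines Bowen's comparison of volumes. Grouping weights by rays is familiar from higher rank dynamics \cite{KS}, and our proof that (S2) is invariant is a shearing argument in the spirit of Ratner \cite{Rat}.

In the other direction, Delabie, Koivisto, Le Ma\^itre and Tessera \cite{DKLMT} obtained orbit equivalences with exponential moments between lamplighter and solvable Baumslag--Solitar groups by matching digits. We apply this idea ray by ray, with Christ's cubes \cite{Chr} in place of digits. On the nilpotent quotient we use the F{\o}lner tilings of \cite{DLT}. For the quasi-isometric theory of polycyclic groups, see \cite{EFW,Pen,OAI}.

\paragraph{Outline of the paper}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:diff} constructs the derivative and proves that it is invertible. Section \ref{sec:weights} proves Theorem \ref{thm:A}. Section \ref{sec:type} shows that Sol type is invariant. Section \ref{sec:construct} builds the orbit equivalences and completes the proof of Theorem \ref{thm:B}. Section \ref{sec:examples} contains the applications.

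\section{Preliminaries}\label{sec:prelim}

In a compactly generated group, $|\cdot|$ is a word length, $d$ is the associated left-invariant metric, $B_r$ is the ball of radius $r$ and $\vol$ is a Haar measure. The letter $K$ denotes a constant that may change from line to line.

\subsection{Measure equivalence}

Let $G$ and $H$ be compactly generated, unimodular, locally compact second countable groups. A \emph{coupling} is a standard measure space $(\Omega,m)$ with commuting measure preserving right actions of $G$ and $H$, together with Borel subsets $X,Y$ carrying finite measures $\mu,\nu$. The action maps $X\times H\to\Omega$ and $Y\times G\to\Omega$ are required to be Borel isomorphisms sending $\mu\otimes\vol$ and $\nu\otimes\vol$ to $m$. We normalize $\mu$ and $\nu$ to be probability measures.

Define $\sh(\omega)\in H$ and $\sg(\omega)\in G$ by $\omega\,\sh(\omega)\in X$ and $\omega\,\sg(\omega)\in Y$, and put
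\[
\alpha(\omega,g)=\sh(\omega)^{-1}\sh(\omega g),\qquad \beta(\omega,h)=\sg(\omega)^{-1}\sg(\omega h).
\]
Then $\alpha$ descends to $X=\Omega/H$, on which $G$ acts preserving $\mu$. We denote this action by $x\cdot g$, so that $\alpha(x,gg')=\alpha(x,g)\alpha(x\cdot g,g')$. The same holds for $\beta$ on $Y=\Omega/G$. If $\omega'=\omega gh$, then
\begin{equation}\label{eq:return}
h=\sh(\omega)\,\alpha(\omega,g)\,\sh(\omega')^{-1},\qquad g=\sg(\omega)\,\beta(\omega,h)\,\sg(\omega')^{-1}.
\end{equation}

The coupling is $\Lp^p$ if all the functions $|\alpha(\cdot,g)|$ and $|\beta(\cdot,h)|$ are in $\Lp^p$. It has an \emph{exponential moment} if they have exponential tails. For countable groups, it is an \emph{orbit equivalence} if $X=Y$.

We use the following standard facts \cite[Appendix A]{BFS}, \cite{KKR}. The definition above agrees with the one that allows null sets. For $p\geq1$, $\Lp^p$-ME is an equivalence relation. An $\Lp^1$ coupling has ergodic $\Lp^1$ components, and it satisfies
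\begin{equation}\label{eq:linear}
\int_X|\alpha(x,g)|\,d\mu(x)\leq K|g|.
\end{equation}
A virtually polycyclic group is $\Lp^\infty$-ME to its model, since a finite index subgroup of it and the model are both cocompact in $G\rtimes T$.

\subsection{Nilpotent groups}

Let $Q$ be a simply connected nilpotent Lie group, identified with its Lie algebra. Choose a decomposition $V_1\oplus\dots\oplus V_s$ adapted to the lower central series, and let $\delta_r$ multiply $V_j$ by $r^j$. The law $*$ of $Q_\infty$ is the locally uniform limit of $\delta_{1/r}(\delta_rp\cdot\delta_rq)$ as $r\to\infty$. By Guivarc'h's estimate, $1+|q|$ is comparable to $1+\max_j\|q_j\|^{1/j}$; see \cite{Bre}. In particular, conjugating an element of length $o(r)$ by one of length $O(r)$ gives an element of length $o(r)$. We write $\ab$ for the projection to the abelianization.

\begin{lem}\label{lem:lln}
Let $s_1,s_2,\ldots\in Q$. Suppose that $\frac1n\sum_{i\leq n}|s_i|$ converges and that $\frac1n\ab(s_1\cdots s_n)\to\ab(e^a)$. Then $d(s_1\cdots s_n,e^{na})=o(n)$.
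\end{lem}

\begin{proof}
Let $v=\ab(e^a)\in V_1$. Cut $\{1,\dots,n\}$ into $M$ consecutive blocks of nearly equal size. Along a subsequence, the products over the blocks, rescaled by $\delta_{1/n}$, converge to points $b_1,\dots,b_M$. Each $b_i$ has first component $v/M$, and its other components are $O(M^{-2})$. By the Baker--Campbell--Hausdorff (BCH) formula, $b_1*\dots*b_M=v+O(1/M)$. As $M$ is arbitrary, $\delta_{1/n}(s_1\cdots s_n)\to v$. The same holds for $\delta_{1/n}e^{na}$.
\end{proof}

\subsection{Triangulable groups}

Let $G$ be triangulable, $C=\exp\ac$, and $\pi:G\to Q$ the projection. The Lie algebra $\ar$ of $R$ is nilpotent and is generated by the $\ag_\la$ with $\la\neq0$. The group $C$ is nilpotent and $G=RC$. We regard weights also as homomorphisms $G\to\re$, and we put $\ag_0=\ac$. The following facts will be used.
\begin{enumerate}
\item[(F1)] For $\xi\in\ar$, the quantities $1+|e^\xi|$ and $\log(2+\|\xi\|)$ are comparable \cite{Gui,Osi}.
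\item[(F2)] For $c\in C$ and $\xi\in\ag_\la$, we have $\|\Ad(c)\xi\|\leq K(1+|c|_C)^Ke^{\la(c)}\|\xi\|$.
\item[(F3)] Every $g\in G$ is a product $uc$ with $c\in C$, $|c|_C\leq K|\pi g|$, $u\in R$ and $|u|\leq K|g|$.
\item[(F4)] Every $u\in R$ with $|u|\leq r$, where $r\geq1$, is a product of at most $K$ elements $e^\xi$ with $\xi\in\ag_\la$, $\la\neq0$ and $\|\xi\|\leq e^{Kr}$.
\end{enumerate}
Fact (F2) holds because $e^{-\la(c)}\Ad(c)$ is unipotent on $\ag_\la$. For (F3), lift a word representing $\pi g$ to $C$. Fact (F4) follows from (F1), because a nilpotent Lie group is boundedly generated, with linear control on lengths, by any generating family of one-parameter subgroups.

From now on $G$ is unimodular.

\begin{lem}[cf.\ \cite{Tes}]\label{lem:pairs}
There is $K_0$ such that for all $\rho\geq1$ there are Borel sets $F,F'$ of positive measure with $B_\rho F\subset F'\subset B_{K_0\rho}$ and $\vol F'\leq K_0\vol F$.
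\end{lem}

\begin{proof}
Take a Borel section $\sigma:Q\to C$ with $|\sigma(q)|_C\leq K|q|$. Let $F(T,\rho)$ be the set of products $u\sigma(q)$ with $u\in R$, $|u|_R\leq T$ and $|q|\leq\rho$. Its volume is the product of the volumes of the corresponding balls of $R$ and $Q$. By (F1), for $T=e^{K\rho}$ with $K$ large, we have $F(T,\rho)B_\rho\subset F(2T,2\rho)\subset B_{K_0\rho}$. Nilpotent groups are doubling, so the inverses of these two sets are as required.
\end{proof}

\begin{lem}\label{lem:thick}
Let $N<G$ be a closed connected subgroup and $U\subset N$ a bounded Borel set. There is a finite set $S\subset U$ such that the sets $uB_1$, $u\in S$, are disjoint and $\vol(SB_1)\geq K^{-1}\vol_N(U)$. The constant depends only on $N$.
\end{lem}

\begin{proof}
Take $S$ maximal with the disjointness property. Then $U\subset S(N\cap B_2)$.
\end{proof}

Put $U_\ell=\exp\au_\ell$. If (S1) holds, then $R=\prod_\ell U_\ell$ and $G=R\rtimes C$, so $C\cong Q$. If (S2) holds as well, then
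\[
cuc^{-1}=\theta_\ell^{\chi_\ell(c)}(u)\qquad(c\in C,\ u\in U_\ell),
\]
where $(\theta^t_\ell)_{t\in\re}$ is a group of automorphisms of $U_\ell$, expanding for $t>0$, with Jacobian $e^t$.

Choose a Euclidean norm on $\au_\ell$ that increases strictly along the nonzero orbits of $\theta_\ell^t$. Set $\|u\|_\ell=e^t$ when $\log\theta_\ell^{-t}(u)$ is a unit vector, and $\|1\|_\ell=0$. Then $\|\theta^t_\ell u\|_\ell=e^t\|u\|_\ell$. By compactness, $\|u^{-1}u'\|_\ell$ is a continuous quasi-metric, and the volume of its balls is proportional to their radius.

\section{Differentiation of integrable cocycles}\label{sec:diff}

In Sections \ref{sec:diff} to \ref{sec:type} we fix an ergodic $\Lp^1$ coupling between unimodular triangulable groups $G$ and $H$. The mean $g\mapsto\int\ab\alpha(x,g)\,d\mu(x)$ is a measurable homomorphism, so it defines a linear map $L:V\to V'$. For $a\in\ac$, we write $a'\in\ac'$ for a lift of the image of $a$ under $L$.

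\subsection{The derivative}

\begin{prop}\label{prop:line}
Let $a\in\ac$. For almost every $x$,
\[
\max_{i\leq n}|\alpha(x\cdot e^{ia},e^a)|=o(n)\quad\text{and}\quad d\big(\pi'\alpha(x,e^{na}),\pi'e^{na'}\big)=o(n).
\]
\end{prop}

\begin{proof}
The first assertion follows from Birkhoff's theorem, which also gives the limit $v(x)=\lim\frac1n\ab\alpha(x,e^{na})$. For $c\in C$, the element $z_n=e^{-na}ce^{na}$ has length $o(n)$, since $C$ is nilpotent. The identity
\[
\alpha(x,c)\,\alpha(x\cdot c,e^{na})=\alpha(x,e^{na})\,\alpha(x\cdot e^{na},z_n)
\]
and \eqref{eq:linear} show that $v$ is $C$-invariant.

Every element of $\exp\ag_\la$, $\la\neq0$, is contracted by some element of $C$. By Mautner's lemma, $v$ is therefore $G$-invariant. So it is constant, equal to its mean $\ab(e^{a'})$. Now apply Lemma \ref{lem:lln}.
\end{proof}

\begin{prop}\label{prop:derivative}
There is a graded homomorphism $\phi:Q_\infty\to Q'_\infty$, with first layer $L$, with the following property. If $r_n\to\infty$, $|g_n|=O(r_n)$ and $\delta_{1/r_n}\pi g_n\to q$, then $\delta_{1/r_n}\pi'\alpha(\cdot,g_n)\to\phi(q)$ in probability.
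\end{prop}

\begin{proof}
Say that a sequence $(g_n)$ \emph{has value} $q'\in Q'_\infty$ if $\delta_{1/r_n}\pi'\alpha(\cdot,g_n)\to q'$ in probability. By the cocycle identity and the invariance of $\mu$, the value of a product is the $*$-product of the values.

A sequence of length $o(r_n)$ has trivial value, by \eqref{eq:linear}. The sequence $(e^{r_na})$ has value $\ab(e^{a'})$, by Proposition \ref{prop:line}.

Let $\xi_n\in\ag_\la$, with $\la\neq0$ and $\|\xi_n\|\leq e^{Kr_n}$. Choose $a\in\ac$ with $\la(a)>K$. By (F2), $e^{\xi_n}=e^{r_na}u_ne^{-r_na}$ with $u_n$ bounded, so $(e^{\xi_n})$ has trivial value. By (F4), every sequence in $R$ of length $O(r_n)$ has trivial value.

Write $q=v_1*\dots*v_m$ with $v_i\in V$, and lift $v_i$ to $a_i\in\ac$. The sequence $w_n=e^{r_na_1}\cdots e^{r_na_m}$ has value $Lv_1*\dots*Lv_m$, and $\delta_{1/r_n}\pi w_n\to q$. If $(g_n)$ is as in the statement, then (F3) writes $w_n^{-1}g_n=u_nc_n$ with $u_n\in R$, $|u_n|=O(r_n)$ and $|c_n|=o(r_n)$. Hence $(g_n)$ has the same value as $(w_n)$.

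It follows that $\phi(q)=Lv_1*\dots*Lv_m$ does not depend on the chosen factorization. This formula defines a homomorphism that commutes with dilations. It is continuous because elements close to the identity have factorizations with $\sum\|v_i\|$ small.
\end{proof}

\subsection{Inverting the derivative}

Let $\psi:Q'_\infty\to Q_\infty$ be the derivative of $\beta$. To compose it with $\phi$, we need an estimate for $\beta(y,h)$ that allows $h$ to depend on $y$.

\begin{lem}\label{lem:twopoint}
Let $\e>0$. There are a constant $K_1$, a function $\eta(\rho)\to0$, and for all large $\rho$ a set $Y_\rho\subset Y$ with $\nu(Y_\rho)\geq1-\e$, with the following property. Whenever $|h|\leq\rho$ and $y,\,y\cdot h\in Y_\rho$,
\[
|\beta(y,h)|\leq K_1\rho,\qquad \big\|\delta_{1/\rho}\pi\beta(y,h)-\psi(\delta_{1/\rho}\pi'h)\big\|\leq\eta(\rho).
\]
\end{lem}

\begin{proof}
Let $F\subset F'\subset H$ be given by Lemma \ref{lem:pairs}. Call $f\in F'$ \emph{bad for $y$} if one of the two displayed inequalities fails for $(y,f)$, with constants $K_2$ and $\eta_2(\rho)$. By \eqref{eq:linear}, Proposition \ref{prop:derivative} and compactness, we can choose $K_2$ and $\eta_2(\rho)\to0$ so that each $f\in F'$ is bad with probability at most $\e/(2K_0)$.

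Let $Y_\rho$ be the set of $y$ for which the bad elements have volume less than $\frac12\vol F$. By Markov's inequality, $\nu(Y_\rho)\geq1-\e$.

Let $y$ and $h$ be as in the statement. Since $hF\subset F'$, there is $f\in F$ such that $f$ is not bad for $y\cdot h$ and $hf$ is not bad for $y$. Both estimates now follow from $\beta(y,h)=\beta(y,hf)\beta(y\cdot h,f)^{-1}$.
\end{proof}

For $M\geq1$ let $\Omega_M=\{\omega:|\sg(\omega)|\leq M,\ |\sh(\omega)|\leq M\}$, a set of finite measure. For $\Omega'\subset\Omega_M$ and $x\in X$, put
\[
w_{\Omega'}(x)=\vol\{h\in H:xh\in\Omega'\}.
\]
The integral of $w_{\Omega'}$ is $m(\Omega')$, and $w_{\Omega_M}\to\infty$ pointwise as $M\to\infty$.

\begin{prop}\label{prop:inverse}
\begin{enumerate}
\item[(1)] The maps $\phi$ and $\psi$ are mutually inverse.
\item[(2)] If $|g_n|\to\infty$, then $|\alpha(\cdot,g_n)|/|g_n|$ does not tend to $0$ in measure on any subset of $X$ of positive measure.
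\end{enumerate}
\end{prop}

\begin{proof}
Fix $\e>0$, and choose $M$ so that $w_{\Omega_M}>0$ outside a set of measure less than $\e$. Apply Lemma \ref{lem:twopoint} with a parameter $\e'$, and let $\Omega'=\Omega_M\cap Y_\rho G$. Then $m(\Omega_M\setminus\Omega')\leq\e'\vol B_M$. If $\e'$ is small enough, then for all large $\rho$ we have $w_{\Omega'}>0$ outside a set of measure $2\e$.

Thus, for each $g$, and for all $x$ outside a set of measure $4\e$, both $w_{\Omega'}(x)$ and $w_{\Omega'}(x\cdot g)$ are positive. For such $x$ there are $\omega\in xH\cap\Omega'$ and $h\in H$ with $\omega gh\in\Omega'$. Suppose in addition that $|\alpha(x,g)|\leq\rho-2M$. Then $|h|\leq\rho$ by \eqref{eq:return}, and the images of $\omega$ and $\omega h$ in $Y$ lie in $Y_\rho$. Lemma \ref{lem:twopoint} and \eqref{eq:return} give
\begin{equation}\label{eq:compose}
|g|\leq K_1\rho+2M,\qquad \delta_{1/\rho}\pi g=\psi\big(\delta_{1/\rho}\pi'\alpha(x,g)\big)+o(1).
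\end{equation}

For (2), take $\rho=|g_n|/(2K_1)$. The first inequality in \eqref{eq:compose} fails for large $n$. Hence $|\alpha(x,g_n)|\leq\rho-2M$ only on a set of measure at most $4\e$, and $\e$ is arbitrary.

For (1), take $\e=1/10$ and a sequence with $|g_n|=O(n)$ and $\delta_{1/n}\pi g_n\to q$. Take $\rho=Kn$, with $K$ so large that $|\alpha(x,g_n)|\leq\rho-2M$ with probability at least $9/10$. Then \eqref{eq:compose} and Proposition \ref{prop:derivative} give $q=\psi\phi(q)$. The situation is symmetric in $G$ and $H$.
\end{proof}

\subsection{Comparing volumes}

\begin{lem}\label{lem:volume}
There are constants $K,M$ with the following property. Let $A\subset G$ be a bounded Borel set. Let $\mathcal E\subset X\times A$ be a Borel set such that $\mu\{x:(x,g)\in\mathcal E\}\geq3/4$ for every $g\in A$. Then, for some $x\in X$,
\[
\vol A\leq K\vol\big(\{\alpha(x,g):(x,g)\in\mathcal E\}\,B_M\big).
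\]
\end{lem}

\begin{proof}
Choose $M$ so that $w_{\Omega_M}\geq1$ on a set $X_0$ of measure at least $3/4$. By Fubini's theorem there is $x$ such that
\[
A_x=\{g\in A:(x,g)\in\mathcal E,\ x\cdot g\in X_0\}
\]
has volume at least $\frac12\vol A$. The pairs $(g,h)\in A_x\times H$ with $xgh\in\Omega_M$ then form a set of measure at least $\frac12\vol A$. For such a pair, $h\in\alpha(x,g)B_M$ by \eqref{eq:return}. For fixed $h$, the elements $g$ with $xgh\in\Omega_M$ have volume at most $\vol B_M$. The lemma follows.
\end{proof}

\section{Invariance of the coarse weights}\label{sec:weights}

In this section and the next, each bound written $o(n)$ is uniform: it depends only on the fixed data and on the $o(n)$ bounds already introduced. We write $t_+=\max(t,0)$.

\subsection{Straight sequences}

Let $b\in\ac'$. A sequence $p_0,\dots,p_n$ in $H$ is \emph{$b$-straight} if, for all $i$,
\[
d(p_i,p_{i+1})\leq o(n)\quad\text{and}\quad d\big(\pi'(p_0^{-1}p_i),\pi'e^{ib}\big)\leq o(n).
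\]
Moving $p_0$ by a distance $o(n)$ preserves straightness.

Choose closed connected normal subgroups $R'=H_0\supset H_1\supset\dots\supset H_m=1$ of $H$ with $H_k/H_{k+1}\cong\re$. The group $H$ acts on this quotient by $e^{\la_k}$, for some $\la_k\in V'^*$. The nonzero $\la_k$ are the weights of $H$, with multiplicity.

\begin{lem}\label{lem:twopaths}
Let $(p_i)$ and $(\tilde p_i)$ be $b$-straight, with $d(p_n,\tilde p_n)\leq o(n)$ and $p_0^{-1}\tilde p_0\in H_k$. Then the class of $p_0^{-1}\tilde p_0$ in $H_k/H_{k+1}$ has absolute value at most $\exp(n\la_k(b)_++o(n))$.
\end{lem}

\begin{proof}
Put $w_i=p_i^{-1}\tilde p_i$, $s_i=p_i^{-1}p_{i+1}$ and $\tilde s_i=\tilde p_i^{-1}\tilde p_{i+1}$, so that $w_{i+1}=s_i^{-1}w_i\tilde s_i$. We show by induction on $j\leq k$ that all the $w_i$ have length $o(n)$ in $H/H_j$. For $j=0$ this follows from straightness, because $\pi'p_0=\pi'\tilde p_0$.

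Assume it for $j$, and work in $H/H_{j+1}$. Write $w_i=z_iv_i$, with $z_i\in H_j/H_{j+1}=\re$ and $|v_i|\leq o(n)$. We can take $v_0=1$ and $z_n=0$. Then
\[
z_{i+1}=e^{-\la_j(s_i)}z_i+\zeta_i,\qquad \zeta_i=s_i^{-1}v_i\tilde s_iv_{i+1}^{-1}\in H_j/H_{j+1}.
\]
Each $\zeta_i$ has length $o(n)$. By (F1) applied in $H/H_{j+1}$, its absolute value is at most $e^{o(n)}$. Put $\tau_i=\la_j(p_0^{-1}p_i)=i\la_j(b)+o(n)$. Solving the recursion backwards gives
\begin{equation}\label{eq:backward}
z_i=-\sum_{l\geq i}e^{\tau_{l+1}-\tau_i}\zeta_l .
\end{equation}
For $j=k$ and $i=0$, this proves the lemma.

If $j<k$, then $z_0=0$, so we also have $z_i=\sum_{l<i}e^{\tau_{l+1}-\tau_i}\zeta_l$. Use this formula if $\la_j(b)\geq0$, and \eqref{eq:backward} otherwise. In both cases $z_i$ has absolute value at most $e^{o(n)}$, hence length $o(n)$ by (F1). This completes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

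For $a_1,\dots,a_N\in V$, define
\[
I_G(a_1,\dots,a_N)=\sum_\la\dim\ag_\la\,\min_j\la(a_j)_+=\sum_\ell\min_j\chi_\ell(a_j)_+ .
\]

\begin{prop}\label{prop:entropy}
We have $I_G(a_1,\dots,a_N)\leq I_H(La_1,\dots,La_N)$.
\end{prop}

\begin{proof}
Lift the $a_j$ to $\ac$, and write $I_G$ and $I_H$ for the two sides. The spaces $\ag_\la$ with $\min_j\la(a_j)>0$ span a nilpotent subalgebra. In the corresponding subgroup, consider the elements $\exp(\sum\xi_\la)$ with $\|\xi_\la\|\leq\exp(n\min_j\la(a_j))$. Lemma \ref{lem:thick} gives a finite set $S_n$ of such elements for which $A_n=S_nB_1$ has volume at least $K^{-1}e^{nI_G}$. By (F1) and (F2),
\[
|e^{-na_j}ue^{na_j}|\leq K\log n\qquad(u\in S_n,\ 1\leq j\leq N).
\]

Let $g\in uB_1$ with $u\in S_n$. By Proposition \ref{prop:line} and \eqref{eq:linear}, the following hold for all $j$ with probability tending to $1$, uniformly in $g$:
\begin{itemize}
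\item the sequence $p_i=\alpha(x,u)\,\alpha(x\cdot u,e^{ia_j})=\alpha(x,ue^{ia_j})$ is $a_j'$-straight;
\item its first term is within $o(n)$ of $\alpha(x,g)$;
\item its last term is within $o(n)$ of $\alpha(x,e^{na_j})$, a point that does not depend on $g$.
\end{itemize}
By Lemma \ref{lem:volume}, $\vol A_n\leq K\vol E$ for a set $E\subset H$ with the following property. There are points $e_1,\dots,e_N\in H$ such that, for each $j$, every element of $E$ starts an $a'_j$-straight sequence ending within $o(n)$ of $e_j$.

The projection $\pi'(E)$ lies in a ball of radius $O(n)$, which has polynomial volume. By Lemma \ref{lem:twopaths}, the fibres of the image of $E$ in $H/H_{k+1}$ over $H/H_k$ have length at most $\exp(n\min_j\la_k(a'_j)_++o(n))$. Integrating along the flag, we get $\vol E\leq e^{nI_H+o(n)}$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The models are $\Lp^1$-ME, so they have an ergodic $\Lp^1$ coupling. By Proposition \ref{prop:inverse}, $\phi$ is an isomorphism and the mean of $\beta$ is $L^{-1}$. Applying Proposition \ref{prop:entropy} in both directions gives $I_G=I_H\circ L$.

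Identify $V'$ with $V$ through $L$, and fix a ray $\ell=\re_{>0}\la$. Choose $a$ with $\la(a)=1$ and a basis $(v_i)$ of $\ker\la$. Consider the family consisting of $a$ and the vectors $a\pm tv_i$. If $t$ is large, every weight of $G$ or $H$ outside $\ell$ is negative on some member of the family. The equality $I_G=I_H$ then reads $\chi_\ell(a)=\chi'_\ell(a)$, where a missing coarse weight counts as $0$. Hence $\chi_\ell=\chi'_\ell$.
\end{proof}

\section{Invariance of Sol type}\label{sec:type}

We keep the identification $V=V'$. The groups $G$ and $H$ now have the same rays and the same coarse weights.

\subsection{Commutation of the rays}

\begin{prop}\label{prop:S1}
If $H$ satisfies \emph{(S1)}, then so does $G$.
\end{prop}

\begin{proof}
Fix a Euclidean norm on $V$, and put $\Sigma=\sum_\ell\|\chi_\ell\|$. For both groups, $\Sigma$ is the sum of the norms of the weights, with multiplicity.

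\emph{An upper bound in $H$.} Let $E_n$ be the set of endpoints of sequences $(p_i)$ that start at $1$, have $O(n)$ steps of length $o(n)$, and satisfy $\|\ab p_i\|\leq n+o(n)$ for all $i$. Decompose each step by (F3), and move the $C'$-parts to the right. An element of $E_n$ becomes $e^{\xi_1}\cdots e^{\xi_N}c$, where $N=O(n)$ and $|c|_{C'}=O(n^2)$. By (F1) and (F2), the $\ah_\la$-component of each $\xi_i$ has norm at most $e^{n\|\la\|+o(n)}$.

By (S1), nonzero brackets only involve weights on a single ray, and the norm is additive on a ray. The BCH formula has polynomially many terms, so $\log(e^{\xi_1}\cdots e^{\xi_N})$ satisfies the same bounds as the $\xi_i$. Therefore $\vol E_n\leq e^{n\Sigma+o(n)}$.

\emph{A lower bound in $G$.} Suppose that $[v,w]\neq0$, where $v\in\ag_\la$, $w\in\ag_\kappa$, and the nonzero weights $\la,\kappa$ lie on different rays. Then $\gamma=\|\la\|+\|\kappa\|-\|\la+\kappa\|$ is positive. Choose a basis $(e_i)$ of $\ar$ adapted to the lower central series of $\ar$, ordered by increasing depth, such that $e_i\in\ag_{\kappa_i}$ for some possibly zero weight $\kappa_i$, and $e_k=[v,w]$ for some $k$.

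For $i\neq k$ and $|t|\leq e^{n\|\kappa_i\|}$, put $g_i(t)=e^{te_i}$. For $|t|\leq e^{n(\|\la\|+\|\kappa\|)}$, let $g_k(t)$ be the group commutator of $\exp(te^{-n\|\kappa\|}v)$ and $\exp(e^{n\|\kappa\|}w)$. It equals $e^{te_k}$ modulo the next term of the lower central series. In exponential coordinates, the map $(t_i)\mapsto\prod_ig_i(t_i)$ is thus triangular with Jacobian $1$. Its image has volume at least $K^{-1}e^{n(\Sigma+\gamma)}$ in $R$. Lemma \ref{lem:thick} gives a finite subset $S_n$ of this image such that $A_n=S_nB_1$ satisfies the same lower bound in $G$.

\emph{Comparison.} For a weight $\kappa'\neq0$, choose $a\in\ac$ that projects to a unit vector of $V$ and satisfies $\kappa'(a)=\|\kappa'\|$. If $\xi\in\ag_{\kappa'}$ and $\|\xi\|\leq Ke^{n\|\kappa'\|}$, then $e^\xi=e^{na}ue^{-na}$ with $|u|\leq K\log n$. So every $g\in A_n$ is a product of boundedly many such excursions and of boundedly many bounded elements.

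Follow this word with the cocycle. By Proposition \ref{prop:line} and \eqref{eq:linear}, we have $\alpha(x,g)B_M\subset E_n$ with probability tending to $1$, uniformly in $g$. Lemma \ref{lem:volume} gives $\Sigma+\gamma\leq\Sigma$, a contradiction.
\end{proof}

\subsection{Absence of shearing}

\begin{prop}\label{prop:S2}
If $H$ is of Sol type, then so is $G$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:S1}, $G$ satisfies (S1). For each ray $\ell$, the group $H$ acts on $U'_\ell$ by
\[
(uc)\star z=u_\ell\,\theta_\ell^{\chi_\ell(c)}(z),
\]
where $u=(u_\ell)\in R'$, $c\in C'$, and $\theta_\ell$ is the flow on $U'_\ell$. Note that $h\star1$ is the $U'_\ell$-coordinate of $h$.

\emph{Step 1: a boundary map.} Let $a\in\ac$ with $\chi_\ell(a)<0$. By Proposition \ref{prop:line}, $\chi_\ell(\alpha(x,e^{na}))=n\chi_\ell(a)+o(n)$, and the increments of $n\mapsto\alpha(x,e^{na})$ have length $o(n)$. By (F1), the increments of $\alpha(x,e^{na})\star1$ are therefore exponentially small. So the limit
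\[
b_\ell(x)=\lim_n\alpha(x,e^{na})\star1
\]
exists almost everywhere.

Let $g\in G$ be such that $g_n=e^{-na}ge^{na}$ has length $o(n)$. Apply both sides of
\[
\alpha(x,g)\,\alpha(x\cdot g,e^{na})=\alpha(x,e^{na})\,\alpha(x\cdot e^{na},g_n)
\]
to the point $1$. The last factor has length $o(n)$ in probability, and $\alpha(x,e^{na})$ contracts exponentially. In the limit,
\begin{equation}\label{eq:equivariant}
\alpha(x,g)\star b_\ell(x\cdot g)=b_\ell(x)\quad\text{almost everywhere.}
\end{equation}

In particular \eqref{eq:equivariant} holds for all $g\in C$. Take $g=e^{n\tilde a}$ with $\chi_\ell(\tilde a)<0$. The law of $b_\ell(x\cdot g)$ does not depend on $n$, so letting $n\to\infty$ shows that $\tilde a$ defines the same map $b_\ell$ as $a$. If $\ell'\neq\ell$, we may thus choose $a$ with $\chi_\ell(a)<0<\chi_{\ell'}(a)$. Hence \eqref{eq:equivariant} also holds for $g\in U_{\ell'}$.

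Put $b=\prod_\ell b_\ell$ and $\tilde\alpha(x,g)=b(x)^{-1}\alpha(x,g)b(x\cdot g)$. By \eqref{eq:equivariant}, $\tilde\alpha(x,c)\in C'$ for $c\in C$, while for $u\in U_\ell$ we can write
\[
\tilde\alpha(x,u)=f(x,u)\,c'(x,u),\qquad f(x,u)\in U'_\ell,\quad c'(x,u)\in C'.
\]
The cocycle identity gives
\begin{equation}\label{eq:scaling}
\|f(x,cuc^{-1})\|_\ell=e^{\chi_\ell(\alpha(x,c))}\,\|f(x\cdot c,u)\|_\ell\qquad(c\in C,\ u\in U_\ell).
\end{equation}

\emph{Step 2: if $u_n\to\infty$ in $U_\ell$, then $f(\cdot,u_n)$ is not tight on any set of positive measure.} Since $\pi u_n=1$, Proposition \ref{prop:derivative} gives $|c'(\cdot,u_n)|=o(|u_n|)$ in probability. The variables $b(x)$ and $b(x\cdot u_n)$ have a fixed law. If $f(\cdot,u_n)$ were tight on a set, then $|\alpha(\cdot,u_n)|/|u_n|$ would tend to $0$ in measure on that set. This contradicts Proposition \ref{prop:inverse}(2).

\emph{Step 3: conclusion.} Suppose that some $a\in\ac$ with $\chi_\ell(a)=0$ does not centralize $\au_\ell$. Since $\ad a$ is nilpotent on $\au_\ell$, there is $w\in\au_\ell$ with $w'=[a,w]\neq0$ and $[a,w']=0$.

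Let $E=\{x:f(x,e^{w'})\neq1\}$. If $E$ were null, the cocycle identity would give $f(\cdot,e^{nw'})=1$ for all $n$, contrary to Step 2. So $\mu(E)>0$.

Conjugation by $c_n=e^{na}$ fixes $e^{w'}$ and sends $e^w$ to $e^{w+nw'}$. By \eqref{eq:scaling}, the set $E$ is invariant under $c_n$, and for $x\in E$,
\[
\|f(x,e^{w+nw'})\|_\ell=\|f(x,e^{w'})\|_\ell\;\frac{\|f(x\cdot c_n,e^w)\|_\ell}{\|f(x\cdot c_n,e^{w'})\|_\ell}.
\]
The quotient is finite on $E$, and its law does not depend on $n$. So the left side is tight on $E$, which contradicts Step 2.
\end{proof}

\section{Construction of orbit equivalences}\label{sec:construct}

\subsection{From F{\o}lner sets to couplings}

Call a sequence of bounded Borel sets $\F_n\subset G$ \emph{F{\o}lner} if, for every $\rho$, the proportion of $x\in\F_n$ with $xB_\rho\subset\F_n$ up to a null set tends to $1$. For a map $\Phi$ defined on a set $\F$, put
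\[
\Lip_\rho\Phi(x)=\sup\{d(\Phi x,\Phi z):z\in\F,\ d(x,z)\leq\rho\}.
\]

Let $G$ be a model of $\G$. A torsion-free finite index subgroup of $\G$ acts freely, properly and cocompactly on $G$, by isometries of a left-invariant Riemannian metric. Cut a bounded fundamental domain into pieces of equal volume, one for each coset. This gives a partition $(D_\gamma)_{\gamma\in\G}$ of $G$ into uniformly bounded cells of equal volume, such that $\gamma\mapsto D_\gamma$ is a quasi-isometry. Define $(D'_\la)_{\la\in\La}$ in the same way, and normalize the Haar measures so that all cells have volume $1$.

\begin{lem}\label{lem:coupling}
Let $\Phi_n:\F_n\to\F'_n$ be measure preserving Borel bijections between F{\o}lner sequences of $G$ and $H$. Suppose that for each $\rho$, the functions $\Lip_\rho\Phi_n$ and $\Lip_\rho\Phi_n^{-1}$ have uniformly bounded $p$-th moments for the normalized measures. Then $\G$ and $\La$ are $\Lp^p$-OE. If these functions have uniform exponential tails, the orbit equivalence has an exponential moment.
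\end{lem}

\begin{proof}
The matrix $P(\gamma,\la)=\vol(D_\gamma\cap\Phi_n^{-1}D'_\la)$ is finitely supported and doubly substochastic. By the Birkhoff--von Neumann theorem, there is a random partial bijection $\sigma$ from $\G$ to $\La$ that matches $\gamma$ with $\la$ with probability $P(\gamma,\la)$. Cells contained in $\F_n$ or $\F'_n$ are matched almost surely.

For each matched $\gamma$, choose $x_\gamma$ uniformly in $D_\gamma\cap\Phi_n^{-1}D'_{\sigma\gamma}$. The expected value of $\sum_\gamma\delta_{x_\gamma}$ is the Haar measure on $\F_n$. For a suitable fixed $\rho$, and for each generator $s$ such that $\gamma s$ is matched,
\begin{equation}\label{eq:edge}
d(\sigma\gamma,\sigma(\gamma s))\leq K\Lip_\rho\Phi_n(x_\gamma)+K.
\end{equation}
The same holds for $\sigma^{-1}$.

Let $f_{\sigma,\gamma}$ be the partial bijection $\gamma'\mapsto\sigma(\gamma)^{-1}\sigma(\gamma\gamma')$, and put
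\[
m_n=\frac1{\vol\F_n}\,\mathbb E\sum_{\gamma\text{ matched}}\delta_{f_{\sigma,\gamma}} .
\]
This is a probability measure on the compact space of partial bijections $f$ with $f(1)=1$. For each $(\gamma',\la')$, translation by $(\gamma',\la')^{-1}$ maps the clopen set $\{f(\gamma')=\la'\}$ onto $\{f(\gamma'^{-1})=\la'^{-1}\}$ and preserves $m_n$. Let $m_\infty$ be a limit point of $(m_n)$. It has the same invariance.

By the F{\o}lner property and \eqref{eq:edge}, $f(s)$ is $m_\infty$-almost surely defined for each generator $s$, and it satisfies the required moment bound. The same holds for $f^{-1}$. By invariance, $m_\infty$ is carried by bijections $\G\to\La$.

Let $\Omega$ be the space of all bijections, on which $\G$ and $\La$ act freely by translation of the source and of the target. The set $\{f(1)=1\}$ is a fundamental domain for both actions, and $m_\infty$ extends to a $\G\times\La$-invariant measure on $\Omega$. The cocycles are given by the values of $f$ and $f^{-1}$.
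\end{proof}

\subsection{Matching the rays}

Let $U$ and $U'$ be nontrivial simply connected nilpotent groups with expanding flows of Jacobian $e^t$. Give them the quasi-norms $\|\cdot\|$ of Section \ref{sec:prelim} and arbitrary Haar measures. In this subsection, balls are taken for these quasi-norms.

\begin{lem}\label{lem:rays}
There are $K,\eta>0$ such that for each $J\geq1$ there is a measure preserving Borel bijection $\Phi:W\to W'$ between bounded subsets of $U$ and $U'$ of volume $J$, with the following properties.
\begin{enumerate}
\item[(1)] Let $t\in\re$ and $m\geq0$. For all $u\in W$ outside a set of volume $Ke^{-\eta m}J$, and all $\tilde u\in W$,
\[
\|u^{-1}\tilde u\|\leq e^t\quad\Longrightarrow\quad\|\Phi(u)^{-1}\Phi(\tilde u)\|\leq Ke^{t+2m}.
\]
\item[(2)] For fixed $t$, the proportion of $u\in W$ whose ball of radius $e^t$ lies in $W$, up to a null set, tends to $1$ as $J\to\infty$.
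\end{enumerate}
The same holds for $W'$ and $\Phi^{-1}$.
\end{lem}

\begin{proof}
We use Christ's theorem \cite[Theorem 11]{Chr} in the space of homogeneous type $U$. It gives nested partitions of $U$, up to null sets, into \emph{cubes}, with one generation for each term of a two-sided geometric progression of sizes. A cube of size $r$ has diameter at most $Kr$ and contains a ball of radius $r/K$, so its volume is comparable to $r$. Moreover, the proportion of its points whose ball of radius $\tau r$ leaves it is at most $K\tau^\eta$. We may assume $\eta\leq1$, and we round sizes up to the next generation.

Take a cube $\mathcal Q$ of size comparable to $J$, with size and volume at least $J$, and assign to it the interval $[0,\vol\mathcal Q)$. Inductively, divide the interval of each cube among its children, in proportion to their volumes. Up to null sets, this defines a measure preserving bijection $\vartheta$ from $\mathcal Q$ onto its interval. Define $\vartheta'$ likewise in $U'$. Put $W=\vartheta^{-1}[0,J)$, $W'=\vartheta'^{-1}[0,J)$ and $\Phi=\vartheta'^{-1}\vartheta$, and discard null sets so that $\Phi$ is a bijection.

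If $e^{t+2m}>J$, then (1) follows from the bound on the diameter of $W'$. Suppose that $e^{t+2m}\leq J$. Outside a set of volume $Ke^{-\eta m}J$, the ball of radius $e^t$ around $u$ lies in the cube of size $e^{t+m}$ containing $u$. Then $|\vartheta u-\vartheta\tilde u|\leq Ke^{t+m}$.

The cubes of size $e^{t+2m}$ in $U'$ have intervals of length at least $e^{t+2m}/K$. So the points within $Ke^{t+m}$ of an endpoint of such an interval have measure at most $Ke^{-m}J$. If $\vartheta u$ is not one of these points, then $\Phi(u)$ and $\Phi(\tilde u)$ lie in a common cube of size $e^{t+2m}$. This proves (1).

For (2), use the cubes of size $\sqrt J$. All but one of those meeting $W$ are contained in $W$ up to a null set. The proportion of points whose ball of radius $e^t$ leaves their cube tends to $0$.
\end{proof}

\subsection{Matching the nilpotent quotients}

The next lemma is the F{\o}lner tiling construction of \cite{DLT}. We include a proof because we need it to respect abelianizations exactly.

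\begin{lem}\label{lem:base}
Let $C,C'$ be simply connected nilpotent groups of class $s\geq2$, and let $C_\infty\to C'_\infty$ be a graded isomorphism with first layer $L$. For suitable Haar measures, there are measure preserving bijections $\Psi_N:T_N\to T'_N$ between F{\o}lner sequences such that $\ab\circ\Psi_N=L\circ\ab$. For each $\rho$ and each $p<s/(s-1)$, the functions $\Lip_\rho\Psi_N^{\pm1}$ have uniformly bounded $p$-th moments.
\end{lem}

\begin{proof}
Identify both groups with one space $V_1\oplus\dots\oplus V_s$, so that they have the same graded bracket and $L$ is the identity. Choose bases of the $V_j$, and let $\mathcal B$ be the half-open unit cube. Each $t\in\delta_{2^N}\mathcal B$ is uniquely a sum $t_0+\dots+t_N$, where $t_0\in\mathcal B$ and, for $k\geq1$, the \emph{digit} $t_k$ is the image under $\delta_{2^{k-1}}$ of an integer point of $\delta_2\mathcal B$.

Put $P_N(t)=t_Nt_{N-1}\cdots t_0$, the product being taken in $C$. The $V_j$-component of $P_N(t)-t$ depends only on the components of $t$ in lower layers. So $P_N$ is injective and preserves Lebesgue measure. Its image $T_N$ lies in a ball of radius $K2^N$. Define $P'_N$ and $T'_N$ using $C'$, and put $\Psi_N=P'_NP_N^{-1}$. This map preserves the $V_1$-component.

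We claim that, for every compact set $B$,
\begin{equation}\label{eq:boundary}
\vol\{x\in T_k:xB\not\subset T_k\}\leq K2^{-k}\vol T_k .
\end{equation}
We argue by induction on the class, the abelian case being clear. Let $t$ be uniform in $\delta_{2^k}\mathcal B$. Let $m\leq k$ be the least index for which $t_m\cdots t_0B\subset T_m$ modulo $V_s$, and put $m=k+1$ if there is none. By induction, $m\geq l$ has probability at most $K2^{-l}$.

Suppose that $m\leq k$ and $b\in B$. Then $t_m\cdots t_0b=\tilde t_m\cdots\tilde t_0z$, where the new digits have the same $V_s$-components as the old ones, and $z\in V_s$ has norm at most $K2^{ms}$. As $V_s$ is central, $P_k(t)b\in T_k$ provided that the $V_s$-component of $t+z$ stays in its range. The $V_s$-component of $t$ is independent of $m$, so this fails for some $b$ with conditional probability at most $K2^{(m-k)s}$. Since $s\geq2$, summing over $m$ proves \eqref{eq:boundary}. In particular $(T_N)$ is F{\o}lner.

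Let $x=P_N(t)$ and $k\leq N$. By \eqref{eq:boundary}, outside a proportion $K2^{-k}$ of points $x$, every $\tilde x=P_N(\tilde t)$ within distance $\rho$ of $x$ has the same digits as $x$ above level $k$. For $k=N$ no point needs to be excluded. Both $x^{-1}\tilde x$ and $\Psi_N(x)^{-1}\Psi_N(\tilde x)$ are then given by the word
\[
(t_k\cdots t_0)^{-1}(\tilde t_k\cdots\tilde t_0),
\]
evaluated in $C$ and in $C'$ respectively.

Rescale by $\delta_{2^{-k}}$. The two brackets then differ by $O(2^{-k})$, and the norms of the letters have bounded sum. By the BCH formula, the two values differ by $O(2^{-k})$. The first is itself $O(2^{-k})$. Hence the $V_j$-component of $\Psi_N(x)^{-1}\Psi_N(\tilde x)$ is $O(2^{k(j-1)})$, and
\[
\Lip_\rho\Psi_N(x)\leq K2^{k(1-1/s)}.
\]
The series $\sum_k2^{-k}2^{kp(1-1/s)}$ converges for $p<s/(s-1)$. The argument for $\Psi_N^{-1}$ is the same.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

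\begin{thm}\label{thm:construct}
Let $\G$ and $\La$ have exponential growth and models $G$ and $H$ of Sol type.
\begin{enumerate}
\item[(1)] If an isomorphism $Q\to Q'$ matches the coarse weights, then $\G$ and $\La$ are OE with an exponential moment.
\item[(2)] If a graded isomorphism $Q_\infty\to Q'_\infty$ matches the coarse weights and $Q$ has class $s\geq2$, then $\G$ and $\La$ are $\Lp^p$-OE for every $p<s/(s-1)$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $G=(\prod U_\ell)\rtimes C$ and $H=(\prod U'_\ell)\rtimes C'$, with the rays matched. In case (1), let $\Psi_N:T_N\to T'_N$ be the restriction of the given isomorphism to the ball of radius $N$. In case (2), take $\Psi_N$ from Lemma \ref{lem:base}. In both cases
\begin{equation}\label{eq:heights}
\chi'_\ell(\Psi_Nc)=\chi_\ell(c).
\end{equation}

In the coordinates $g=uc$, the Haar measure of $G$ is the product of Haar measures on the $U_\ell$ and on $C$, and likewise for $H$. There is at least one ray. So we can choose the factors to make $\Psi_N$ measure preserving and to obtain the normalizations required in Lemma \ref{lem:coupling}.

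Let $\Phi_\ell:W_\ell\to W'_\ell$ be given by Lemma \ref{lem:rays}, with a parameter $J=J(N)$. Define
\[
\Phi_N:\Big(\prod_\ell W_\ell\Big)T_N\longrightarrow\Big(\prod_\ell W'_\ell\Big)T'_N,\qquad (u_\ell)\,c\longmapsto(\Phi_\ell u_\ell)\,\Psi_N(c).
\]
This is a measure preserving bijection.

Let $g=uc$ and $\tilde g=\tilde u\tilde c$ satisfy $d(g,\tilde g)\leq\rho$. Since $g^{-1}\tilde g=(c^{-1}u^{-1}\tilde uc)(c^{-1}\tilde c)$, there is $K=K(\rho)$ such that
\[
|c^{-1}\tilde c|_C\leq K,\qquad\|u_\ell^{-1}\tilde u_\ell\|_\ell\leq Ke^{\chi_\ell(c)}.
\]
By Lemma \ref{lem:rays}(2), the domains of the maps $\Phi_N$ are F{\o}lner if $J(N)$ grows fast enough. So are their images.

Fix $c$ and $m\geq0$, and apply Lemma \ref{lem:rays}(1) with $e^t=Ke^{\chi_\ell(c)}$. Outside a proportion $Ke^{-\eta m}$ of the points $u$, we get
\[
\|\Phi_\ell(u_\ell)^{-1}\Phi_\ell(\tilde u_\ell)\|_\ell\leq Ke^{\chi_\ell(c)+2m}\quad\text{for all }\ell .
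\]
By \eqref{eq:heights}, the $U'_\ell$-coordinate of $\Phi_N(g)^{-1}\Phi_N(\tilde g)$ then has quasi-norm at most $Ke^{2m}$. Its length is at most $K(1+m)$, by (F1). For these points $g$,
\[
\Lip_\rho\Phi_N(g)\leq K(1+m)+K\Lip_K\Psi_N(c).
\]
The last term is bounded in case (1), and it has bounded $p$-th moments in case (2). The same estimates hold for $\Phi_N^{-1}$, and Lemma \ref{lem:coupling} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Clearly (4) implies (2), and (2) implies (1). That (1) implies (3) follows from Theorem \ref{thm:A} and Proposition \ref{prop:S2}, with the roles of $G$ and $H$ exchanged in the latter.

Assume (3). If there are no weights, both groups are virtually nilpotent, and (2) follows from Theorem \ref{thm:nil}. Otherwise both groups have exponential growth. If $Q$ is abelian, then so is $Q'$, and the graded isomorphism is an isomorphism $Q\to Q'$. Theorem \ref{thm:construct}(1) then gives (4). If $Q$ is not abelian, Theorem \ref{thm:construct}(2) gives (2).
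\end{proof}

\section{Applications}\label{sec:examples}

Let $\ze^k$ act on $\ze^n$. Write each matrix as the commuting product of an elliptic part, a part with positive eigenvalues, and a unipotent part. Discarding the elliptic parts gives a model $\re^n\rtimes\re^k$ of $\ze^n\rtimes\ze^k$. Its weights are the nonzero logarithms of the moduli of the eigenvalues. Condition (S1) always holds, and (S2) holds if $k=1$ or if the matrices are semisimple. In the semisimple case $Q$ is abelian.

\subsection{Abelian-by-cyclic groups}

\begin{proof}[Proof of Corollary \ref{cor:cyclic}]
For the model of $\G_M$ we have $Q=E\rtimes\re$. Here $E$ is the real generalized eigenspace of $M$ for the eigenvalues of modulus one, and $t\in\re$ acts by $e^{tN}$, where $N$ is nilpotent with Jordan blocks of sizes $J(M)$. A Jordan basis shows that $Q$ is a Carnot group. The coarse weights are $\pm h\,dt$ for some $h>0$.

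An isomorphism $Q\to Q'$ that matches the coarse weights maps $E=\ker dt$ to $E'$. It therefore conjugates $N$ to a nonzero multiple of $N'$. So if the groups are $\Lp^1$-ME, Theorem \ref{thm:A} gives $J(M)=J(M')$.

Conversely, if $J(M)=J(M')$, there is a linear isomorphism $P:E\to E'$ with $PN=(h/h')N'P$. The isomorphism $(v,t)\mapsto(Pv,th/h')$ matches the coarse weights, and Theorem \ref{thm:construct}(1) applies.
\end{proof}

\subsection{Groups of units}

\begin{proof}[Proof of Corollary \ref{cor:fields}]
(1) Let $k$ have $r\geq2$ archimedean places. By Dirichlet's unit theorem, $Q=\re^{r-1}$, and there are $r$ coarse weights, whose only linear relation is that their sum is zero. Any two such configurations are linearly equivalent. Theorem \ref{thm:B} shows that $r$ is a complete invariant.

(2) Let $k$ be totally real of degree $4$, and let $A\cong\ze^2$ be a group of units. Under the logarithmic embedding, $A$ spans a plane $\Pi$ in the hyperplane $\sum x_i=0$ of $\re^4$. The weights of $\mathcal O_k\rtimes A$ are the restrictions to $\Pi$ of the four coordinates. The planes obtained in this way are dense among the planes of the hyperplane. So for infinitely many of them, no two weights are proportional. For these planes, the set $\W(G)$ up to linear equivalence determines $\Pi$ up to a permutation of the coordinates. Theorem \ref{thm:A} gives infinitely many classes.
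\end{proof}

\subsection{Groups that are not of Sol type}

Let $M\in\mathrm{SL}_2(\ze)$ be hyperbolic. The following two examples show that each of (S1) and (S2) carries information beyond Theorem \ref{thm:A}.

First, lift $M$ to an automorphism of the integral Heisenberg group, and form the semidirect product with $\ze$. This group has the same invariants $(Q_\infty,\W)$ as $\G_M$, but its model violates (S1). By Theorem \ref{thm:B}, it is not $\Lp^1$-ME to $\G_M$.

Second, let $\ze^2$ act on $\ze^2\otimes\ze^2$ through $M\otimes I$ and $I\otimes\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The resulting group $\ze^4\rtimes\ze^2$ has the same invariants as $\G_M\times\ze$. Its model satisfies (S1) but not (S2), so it is not $\Lp^1$-ME to $\G_M\times\ze$.

\end{document}
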